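\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\TT}{{\mathbb{T}}}
\newcommand{\BB}{{\mathbb{B}}}
\newcommand{\sD}{{\mathcal{D}}}
\newcommand{\sA}{{\mathcal{A}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Int}{int}

\begin{document}
\title{Unknotting in $O(n^5\log n)$ Reidemeister Moves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every diagram of the unknot with $n$ crossings can be converted to the trivial diagram by $O(n^5\log n)$ Reidemeister moves. The best previous bound, due to Lackenby, was $(236n)^{11}$, and the best known lower bound is quadratic. We show that a suitable normal spanning disk, although its area may be exponential, can be taken apart by $O(n)$ generations of cuts of length $O(n)$. We then simplify all of its parts in parallel.
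\end{abstract}

\noindent{\em Keywords}: unknot, Reidemeister move, grid diagram, normal surface, Brouwer homeomorphism

\section{Introduction}

A knot diagram represents the unknot exactly when some sequence of Reidemeister moves takes it to the {\em trivial diagram}, a loop with no crossings. It is natural to ask how long this sequence must be in terms of the number $n$ of crossings.

Hass and Lagarias \cite{HL} obtained the bound $2^{10^{11}n}$ by sliding the knot across a normal spanning disk, and Suh \cite{Suh} lowered the constant in the exponent to $10^5$. Spanning disks can be forced to have exponential area \cite{HST}, which limits that method. Lackenby \cite{La15} combined normal surfaces with Dynnikov's monotonic simplification of grid diagrams \cite{Dy} and proved the bound $(236n)^{11}$. To our knowledge this has not been improved; it is the bound used for the unknot in his recent treatment of all link types \cite{La26}. In the other direction, Hass and Nowik \cite{HN} found diagrams that need quadratically many moves. We lower the exponent from $11$ to $5$, up to a logarithm.

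\begin{theorem}\label{main}
There is a constant $c$ such that, for $n\ge2$, every diagram of the unknot with $n$ crossings can be taken to the trivial diagram by at most $c\,n^5\log n$ Reidemeister moves. All diagrams in the sequence have at most $c\,n^2$ crossings.
\end{theorem}

A quadratic bound on the intermediate crossing numbers was already known \cite{Dy,HK,La15}. All constants in this paper, including those implied by $O(\cdot)$, are absolute, but we do not compute them. We do not reach the quadratic lower bound, and the true exponent remains unknown.

Theorem~\ref{main} is deduced from a result on grid diagrams. A {\em shuffle} is an arbitrarily long sequence of exchanges and cyclic permutations that moves only columns or only rows. A {\em rectangle move} pushes the knot across one empty rectangle. Both are defined in \S2. In \S4 we associate to a diagram $\sD$ with $n$ crossings a grid diagram $G(\sD)$ of size $O(n)$.

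\begin{theorem}\label{grid}
If $\sD$ is a diagram of the unknot with $n\ge 2$ crossings, then $G(\sD)$ can be taken to a grid diagram of size two by $O(n^2\log n)$ shuffles and rectangle moves, through grid diagrams of size $O(n)$.
\end{theorem}

Our methods have two sources. The first is the simplification of foliated spanning surfaces, developed by Birman and Menasco \cite{BM}, Cromwell \cite{Cr} and Dynnikov \cite{Dy}. We use the form given to it by Dynnikov and Prasolov \cite{DP1,DP2}, in which a surface is a union of rectangles and is simplified by removing bigons between two families of curves. The second is Lackenby's use of the parallelism between sheets of a normal surface. He shows that a minimal surface has no large Euclidean region, deduces that one move removes an inverse polynomial fraction of its area, and repeats with a new minimal surface. We choose a disk only once. Brouwer's theory of plane homeomorphisms takes the place of the analysis of Euclidean regions, and it yields short cuts at every scale. We then remove bigons in large batches, and show that the cost of a batch does not depend on its size.

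In \S2 we describe rectangular disks and outline the proof of Theorem~\ref{grid}. In \S3 we remove bigons in parallel. The spanning disk is chosen in \S4 and cut up in \S5, and Theorem~\ref{grid} is proved in \S6. In \S7 we bound the number of Reidemeister moves needed for a shuffle, and in \S8 we deduce Theorem~\ref{main}.

\section{Grid diagrams and rectangular disks}

In this section we define the moves of Theorem~\ref{grid} and show how a spanning disk produces them.

Let $\TT=\mathbb R/\mathbb Z$, and write $[a,b]$ for the positive arc from $a$ to $b$. A {\em grid diagram} of {\em size} $m$ is a set of $2m$ points of $\TT^2$, lying two on each of $m$ vertical circles, the {\em columns}, and two on each of $m$ horizontal circles, the {\em rows}. Cut the torus open to a square and join the two points of each column and of each row by a segment, with columns passing over rows. This gives a planar diagram, which for us is always that of a knot.

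Each column determines a pair of rows. Two columns {\em conflict} if their pairs share a row or are linked in $\TT$. A {\em column shuffle} is a continuous motion of the columns around $\TT$ in which conflicting columns never meet. {\em Row shuffles} are defined symmetrically. A {\em rectangle move} uses a rectangle $[x,x']\times[y,y']$ that meets the grid diagram in exactly one, two adjacent, or three of its corners. It replaces these by the other corners, provided that the result is a grid diagram.

A {\em rectangular disk} is a disk $Q$ divided into quadrilateral {\em tiles}, with the following data. The vertices are divided into columns and rows, and each edge joins a column to a row. The columns have distinct coordinates in $\TT$, as do the rows, so each edge is represented by a point of $\TT^2$. Each tile is represented by a rectangle whose corners are its four edges. We require:
\begin{itemize}
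\item[(R1)] Distinct edges are distinct points, and a rectangle contains none of these points other than its own corners.
\item[(R2)] An edge shared by two tiles is the upper right corner of one and the lower left corner of the other, or the upper left corner of one and the lower right corner of the other.
\end{itemize}
The boundary edges form a grid diagram, denoted $\partial Q$. A tile is {\em removable} if it meets $\partial Q$ in an arc of one, two or three edges. Deleting it changes $\partial Q$ by a rectangle move.

In each tile, join the midpoints of the upper right and lower left edges by a red arc, and those of the other two edges by a blue arc. By (R2) these arcs form a family of disjoint red curves and a family of disjoint blue curves, the {\em pattern} of $Q$. Crossings of the pattern correspond to tiles, and complementary regions to vertices. Interior vertices have even valence, and those of valence two correspond to bigons.

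These notions, and the move in the next lemma, are those of \cite{DP1,DP2}, where they are called rectangular diagrams of surfaces, dividing configurations and wrinkle reduction. Let $x$ be an interior vertex of valence two, say a column. Its tiles have the form
\[
R_1=[x_1,x]\times[y_1,y_2],\qquad R_2=[x,x_2]\times[y_2,y_1].
\]

\begin{lemma}\label{bigon}
Suppose that $x_1$ and $x_2$ are not both on $\partial Q$. Delete $R_1$ and $R_2$ and identify the paths $y_1x_1y_2$ and $y_1x_2y_2$, which removes the bigon from the pattern. After moving columns only, the result is a rectangular disk whose boundary differs from $\partial Q$ by a column shuffle.
\end{lemma}

\begin{proof}
By (R1), $x_1\ne x_2$, since otherwise $R_1\cup R_2$ is a sphere, and the arcs $[x_1,x]$ and $[x,x_2]$ meet only in $x$. Let $A$ and $B$ be the sets of columns interior to these arcs. The points on $A$ lie in the open band of rows $(y_2,y_1)$ and those on $B$ in the open band $(y_1,y_2)$. The points on $x_1$ and $x_2$ lie in the respective closed bands. Replace the order $x_1,A,x,B,x_2$ by $B,x^*,A$, where $x^*$ is the merged vertex. Let each remaining tile keep its left, right, top and bottom vertices. Boundary columns that pass each other do not conflict, so $\partial Q$ is shuffled.

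Let $I\times I'$ be a remaining tile. If $y_1$ or $y_2$ is interior to $I'$, then $I$ misses $x_1,x,x_2$ and spans the same columns as before. Otherwise $I'$ lies in one of the closed bands, say $[y_1,y_2]$. Apart from the corners of $R_1$, the points in this band lie on columns outside $[x_1,x]$, and by (R2) so do the sides of our tile. The cyclic order of these columns is unchanged, and the corners of $R_1$ are deleted or identified with corners of $R_2$. In both cases the tile gains no point, so (R1) holds. The points $(x_1,y_i)$ and $(x_2,y_i)$ are corners of opposite kinds of $R_1$ and $R_2$, which gives (R2) at the two merged edges.
\end{proof}

\begin{lemma}\label{collar}
If $\partial Q$ has size $m$, then $Q$ lies in the interior of a rectangular disk obtained by attaching at most $4m$ tiles. Each attachment is a rectangle move, and all boundaries have size at most $3m$.
\end{lemma}

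\begin{proof}
Treat the $2m$ boundary vertices of $Q$ in turn. Let $x$ be one, say a column. The sides of the rectangles at $x$ cover an arc $[y,y']$ of this column. If the first and last rectangles lie on opposite sides of the column, attach a tiny square diagonally at $(x,y')$. Now they lie on the same side. Attach a very thin rectangle on the other side, along the complementary arc. This preserves (R1) and (R2) and makes $x$ interior.
\end{proof}

The next lemma is a version of the Euler characteristic argument of \cite{Dy}.

\begin{lemma}\label{finish}
If $Q$ has $a$ tiles and $\partial Q$ has size $m$, then at most $a$ shuffles and rectangle moves take $\partial Q$ to a grid diagram of size two, through sizes at most $m+1$.
\end{lemma}

\begin{proof}
Suppose $a>1$. It suffices to reduce $a$ without lengthening the boundary. A {\em cut} is a properly embedded edge path of length one or two. Let $Q'$ be a disk with fewest tiles that is split off by a cut, or $Q'=Q$ if there is no cut. If $d$ denotes valence in $Q'$, then
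\[
\sum_{\rm interior}(4-d)+\sum_{\rm boundary}(3-d)=4 .
\]
The vertices of the cut contribute at most $3$, so some other vertex of $Q'$ has valence two.

Suppose that this vertex $u$ is on $\partial Q$, and let $uvwv'$ be its tile. The edges $vw$ and $wv'$ are not both cuts. If they were, they would split off two disks, one containing $Q\setminus Q'$ and the other smaller than $Q'$. Hence the tile is removable and has at least two boundary edges.

Otherwise we have an interior vertex $x$, with notation as above. If Lemma~\ref{bigon} does not apply, then $x_1,x_2\in\partial Q$, and $Q\setminus Q'$ lies on one side of $R_1\cup R_2$, say that of $y_2$. By minimality the path $x_1y_1x_2$ lies in $\partial Q$. If $y_2$ is interior, remove $R_1$ and then $R_2$. If not, then as before $x_1y_2$ and $y_2x_2$ are not both cuts, so $R_1$ or $R_2$ is removable and has two boundary edges.
\end{proof}

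We can now outline the proof of Theorem~\ref{grid}. We find a rectangular disk with boundary $G(\sD)$. It may have exponentially many tiles, but its pattern consists of $O(n)$ arcs. Once all bigons are gone only $O(n^2)$ tiles remain, and Lemma~\ref{finish} applies. Any number of column bigons can be removed in one shuffle, and likewise for rows. So the problem is to remove all bigons in few parallel steps. In \S3 we show that $O(k\log k)$ steps suffice to merge pieces that are already free of bigons along cuts of length $k$. In \S5 we show that $O(n)$ generations of such mergers, with $k=O(n)$, assemble the whole disk.

\section{Removing bigons in parallel}

In this section a {\em pattern} consists of a family of disjoint red arcs and a family of disjoint blue arcs, properly embedded in a disk and crossing transversely. It is {\em taut} if no two arcs cross twice. A {\em bigon} is a complementary region bounded by one red and one blue segment. A {\em step} removes, by isotopy, any set of bigons no two of which share a corner.

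The {\em cells} of a connected graph containing the boundary of the disk are the components of its complement. They are open disks, and we apply the terms above to a cell by shrinking it slightly.

\begin{theorem}\label{merge}
Let $\Gamma$ be a connected graph that contains the boundary of the disk and meets the pattern transversely in at most $k$ points, where $k\ge2$. If the pattern is taut in each cell of $\Gamma$, then it can be made taut in $O(k\log k)$ steps.
\end{theorem}

\begin{lemma}\label{shortarcs}
A pattern in which each arc has at most $\lambda$ crossings can be made taut in $2\lambda$ steps.
\end{lemma}

\begin{proof}
Keep the red arcs fixed, and choose one component of their complement as a root. An {\em excursion} at a red arc $a$ is a blue subarc meeting $a$ exactly in its endpoints. With a segment of $a$ it bounds a half-disk. It is {\em outward} if it lies on the side of $a$ away from the root. A crossing is an endpoint of at most one outward excursion.

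For distinct outward excursions, write $\eps\prec\eps'$ if they are at the same red arc and $\eps$ lies in the half-disk of $\eps'$. Write $\eps\sqsubset\eps'$ if $\eps$ is a subarc of $\eps'$. Every crossing on the boundary of the half-disk of $\eps'$, other than its two corners, is an endpoint of an excursion preceding $\eps'$ in one of these senses. Once those are removed, $\eps'$ bounds a bigon.

Suppose $\eps_1\sqsubset\eps_2\prec\eps_3$, with $\eps_1$ at $a'$. The part of the half-disk of $\eps_3$ beyond $a'$ contains $\eps_1$, and is bounded by segments of $a'$ and subarcs of $\eps_3$. One of these subarcs $\eps_2'$ encloses $\eps_1$, so $\eps_1\prec\eps_2'\sqsubset\eps_3$. Any chain can therefore be rearranged, keeping its length, into a $\prec$-chain followed by a $\sqsubset$-chain. The first lies along one red arc and the second along one blue arc, so each has at most $\lambda/2$ terms. By removing all minimal excursions at each step, we remove all outward excursions in $\lambda$ steps.

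Now no blue arc returns to a red arc that it has crossed outward. So a blue arc crosses each red arc at most twice, and each crossing is an endpoint of at most one excursion. The same argument removes the remaining excursions in $\lambda$ more steps.
\end{proof}

Let $A$ be a disk with a taut pattern. List the endpoints of its arcs in order around $\partial A$, starting from a base point. A {\em system of cups} is a family of disjoint arcs outside $A$, each joining two endpoints of the same color, such that every endpoint listed between the two ends of a cup belongs to a cup. Adding the cups gives a pattern in a larger disk; we assume that no closed curve is formed.

\begin{lemma}\label{cups}
Suppose that $A$ has $m$ arcs and that the second ends of all cups lie in a block of at most $j$ consecutive endpoints, where $j$ is a power of two. Then the enlarged pattern can be made taut in $24j\log_2j+6m$ steps.
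\end{lemma}

\begin{proof}
If $j=1$, each arc has at most $2m$ crossings and Lemma~\ref{shortarcs} applies. Let $j>1$. The first ends of the cups lie in the block or among the $j$ endpoints just before it. So all cups are attached along an interval $I\subset\partial A$ with at most $2j$ endpoints.

Join the ends of $I$ by an arc $\gamma$ in $A$ that crosses the pattern as few times as possible. Then $\gamma$ crosses each arc at most once. Otherwise some subarc of the pattern would meet $\gamma$ just in its ends. By tautness, every arc crossing this subarc would also cross the part of $\gamma$ between its ends, and rerouting $\gamma$ along it would save two crossings.

The disk $H$ between $\gamma$ and $I$ has at most $2j$ arcs, since each has an end on $I$. Attach to $H$ the cups whose second ends lie in the first half of the block, and make the result taut. Then do the same with the remaining cups. By induction this takes at most
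\[
2\bigl(12j\log_2(j/2)+12j\bigr)=24j\log_2 j
\]
steps. No arc of $A\setminus H$ has both ends on $\gamma$. Hence every arc of the whole pattern now consists of at most three subarcs, each lying in a taut disk with at most $m$ arcs. Lemma~\ref{shortarcs} finishes the job in $6m$ steps.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{merge}]
Shrink the cells of $\Gamma$ slightly, and join them along a dual spanning tree by thin bands that miss the pattern. This gives a taut disk $A$ containing all crossings and having at most $2k$ endpoints. The arcs outside $A$ that return to $A$ form a system of cups. Apply Lemma~\ref{cups}.
\end{proof}

\section{A normal spanning disk}

In this section we place the knot in a cell structure with bounded local complexity. We then choose a spanning disk whose parallel parts have no holes.

Let $\sD$ have $n$ crossings. Add at most $n$ kinks to make its writhe zero. Choose a simple closed curve $\beta$ that contains a short piece of the upper strand at each crossing, and crosses $\sD$ in $O(n)$ further points. For example, take the boundary of a thin neighborhood of a spanning tree of $\sD$, and push a finger of it onto the upper strand at each crossing. The rest of $\sD$ consists of disjoint arcs. Along each, place a thin disk having that arc in its boundary. Let $Z$ be the union of the boundaries of these disks, taken transverse to $\beta$. Then $\sD\subset\beta\cup Z$.

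The faces of the graph $\beta\cup Z$ are polygons with sides alternately in $\beta$ and $Z$. Such a polygon can be cut into pieces having at most three sides in $\beta$ by a zigzag of diagonals, at most two of which end on any one side in $\beta$. Do this for the faces inside $\beta$, adding to $Z$ the boundary of a thin disk around each diagonal. Then do it for the faces outside $\beta$. Now $\beta\cup Z$ has $O(n)$ vertices and its faces have boundedly many sides.

Regard the plane as lying in the equatorial sphere of $S^3$, with $\beta$ a great circle. The two hemispheres bounded by $\beta$ and the two perpendicular to them are four {\em pages}, which divide $S^3$ into four {\em wedges}. Let $\Sigma$ be the graph, over the equatorial sphere, of a small function vanishing transversely along $Z$. The pages meet $\Sigma$ in a copy of $\beta\cup Z$. They cut a thin product neighborhood $M$ of $\Sigma$ into $O(n)$ {\em prisms}. Each prism has boundedly many {\em walls}, which lie in pages, and {\em posts}, which lie in $\beta$.

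Draw $\sD$ on $\Sigma$ and raise the upper strands slightly within the walls. This gives a knot $K\subset M$ made of $O(n)$ arcs in walls. Consecutive arcs lie in different pages, and each post meets $K$ at most twice. The components of the posts minus $K$ are called {\em segments}. The grid diagram $G(\sD)$ has a column for each point of $K\cap\beta$, a row for each arc of $K$, and a point for each incidence. The columns are ordered along $\beta$ and the rows by their pages; arcs in one page are ordered arbitrarily.

Now let $K$ be unknotted. Since the writhe is zero, the narrow ribbon on the left of $K$, parallel to $\Sigma$, extends to a spanning disk. This disk can be pushed into $\Int M$, because the complement of $M$ consists of two balls. We consider such disks that are transverse to the walls and posts away from $K$. The {\em vertices} of a disk are its points on posts, its {\em edges} are its arcs in walls, and its {\em faces} are the closures of its components in the open prisms. A disk is {\em least} if it has the fewest vertices and, subject to this, the fewest closed curves in walls.

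\begin{lemma}\label{normal}
A least disk has no closed curves in walls. Its faces are disks, and each face meets each segment at most once.
\end{lemma}

\begin{proof}
An innermost closed curve in a wall can be removed by exchanging the disks that it bounds. A face that is not a disk has a compressing disk in its prism. The boundary of the compressing disk bounds a subdisk of the spanning disk containing vertices, and exchanging these disks removes them. Finally, suppose that some face meets a segment twice. By the Jordan curve theorem on the boundary of its prism, some face contains two consecutive vertices on that segment. An isotopy across the disk between this face and the segment removes both.
\end{proof}

So faces have bounded size. A face is {\em interior} if it misses $K$. Two interior faces have the same {\em type} if they lie in the same prism and their boundaries pass through the same cyclic sequence of segments and walls. There are $O(n)$ types. The faces of one type are parallel and form a {\em stack}, and the product regions between consecutive faces of a stack are {\em gaps}. Each of the $O(n)$ faces meeting $K$ counts as a stack by itself. We fix a least disk $S$ for which the vector $x(S)$, listing the number of interior faces of each type, is lexicographically smallest.

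Let $\hat S=S^+\sqcup S^-$ consist of two copies of $S$, one for each side. A face $F$ of $\hat S$ determines a {\em directed stack}. Let $\tau(F)$ be the number of faces of the stack beyond $F$ in this direction. Let $U_k$ be the union of the closed faces with $\tau\ge k$. Let $N=O(n)$ be the sum, over all directed stacks, of the number of sides of a face in the stack.

Sliding each face of $U_1$ to the next face of its directed stack defines a map $f:U_1\to\hat S$. On vertices it is passage to the next vertex along a post, so it is well defined and cellular. It extends to an orientation-preserving embedding of a neighborhood of $U_1$. The iterate $f^k$ is defined on $U_k$ and has no fixed point.

Consider the equivalence relation on edges generated by identifying corresponding sides of consecutive faces in a stack. Each class lies in one wall, between two prisms. A vector $y$ indexed by the stacks of interior faces is {\em balanced} if, for every class, the sum of $y$ over the stacks having a side in that class is the same in the two prisms.

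\begin{theorem}\label{disk}
\textup{(i)} For $k\ge1$, every simple closed curve in $U_k$ bounds a disk in $U_k$.

\textup{(ii)} The only balanced vector is zero.

\textup{(iii)} The disk $S$ has at most $2^{O(n)}$ faces.
\end{theorem}

Part (i) is a variant of the description of vertex surfaces by Jaco and Tollefson \cite{JT}, and (iii) is the determinant estimate of \cite{HLP,HL}.

\begin{proof}
(i) Let $\BB$ be the ball complementary to a thin neighborhood of $S$, so that $\partial\BB=S^+\cup S^-$. A slight thickening of the union of the gaps is an $I$-bundle in $\BB$. Its horizontal boundary $U^*$ is a regular neighborhood of $U_1$. A ball contains no properly embedded M\"obius band, so the bundle is a product. We show that all components of $U^*$ are disks.

If not, some component $V$ has a boundary curve $c$ bounding a disk $D\subset\partial\BB\setminus K$ on the side away from $V$. Choose $D$ innermost. Let $V'$ be the component at the other end of the product over $V$. Let $A$ be the vertical annulus over $c$, and let $D'\subset\partial\BB\setminus K$ be the disk bounded by its other end. By the choice of $D$, the component $V'$ is not inside $D$. If $D\subset D'$, then $V\subset D'\setminus D$, and replacing $D'$ by $A\cup D$ in $S$ reduces the number of vertices. So $D$ and $D'$ are disjoint, and $D\cup A\cup D'$ bounds a ball $W\subset\BB$. The product over $V$ lies outside $W$, so $V'$ lies outside $D'$.

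Let $[D]$ count by type the faces whose centers lie in $D$, and define $[D']$ likewise. Replacing $D$ in $S$ by $A\cup D'$ gives a spanning disk with vector $x(S)-[D]+[D']$, since the thin strips along $c$ are parallel to those along the other end of $A$. The opposite replacement gives $x(S)+[D]-[D']$. The vertex counts of these two disks average to that of $S$, so both are least. The choice of $S$ then forces $[D]=[D']$.

Hence an arc running through the centers of a stack crosses $\partial W$ an even number of times. In each prism, the complementary regions of $S$ that are not gaps are connected to each other by such arcs, and one of them touches the top of $M$. So all these regions, in all prisms, lie on the same side of $\partial W$, apart from the thickening. This is the outside, as one sees next to $K$. But $D$ contains the center of a face with $\tau=0$, and the region next to it is inside $W$. This contradiction proves (i) for $k=1$.

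If a simple closed curve lies in $U_{k+1}$, the disk $D$ that it bounds lies in $U_1$. By induction $f(D)\subset U_k$, so $D\subset U_{k+1}$.

(ii) Otherwise there is a balanced integer vector $y$ with an odd entry. Take one face from each stack where $y$ is odd. Their sides in each class can be joined in pairs by rectangles in the wall. This gives a mod~2 cycle contained in the union of $S$ and the closed gaps. An arc through the centers of one of the chosen stacks meets the cycle once. Since $\partial\BB\setminus U^*$ is connected, the ends of this arc can be joined without meeting $S$ or the gaps. This gives a loop with odd intersection number with a cycle in $S^3$, which is impossible.

(iii) The nonzero entries of $x(S)$ satisfy the balance equations, with a right-hand side of norm $O(n)$ coming from the faces that meet $K$. The matrix has $O(n)$ integer columns of bounded norm, which are independent by (ii). Cramer's rule and Hadamard's inequality bound the entries by $2^{O(n)}$.
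\end{proof}

\section{Short cuts in the spanning disk}

In this section we prove the following property of $S$, using only Theorem~\ref{disk}.

\begin{theorem}\label{cuts}
There are connected subgraphs $\partial S=\Lambda_0\subset\Lambda_1\subset\dots\subset\Lambda_q$ of the $1$-skeleton of $S$, with $q=O(n)$ and $\Lambda_q$ the whole $1$-skeleton, such that the closure of each cell of $\Lambda_i$ contains $O(n)$ edges of $\Lambda_{i+1}$.
\end{theorem}

We descend through the stacks, halving $\tau$ at each stage. As in the study of compressed curves \cite{AHT,EN}, the difficulty comes from spirals, along which $\tau$ drops slowly. Lemma~\ref{key} provides a short path across any spiral.

Distances are measured in the $1$-skeleton. A {\em region of level} $k$ is a component of $U_k$. By Theorem~\ref{disk}(i), a region is contractible and has connected boundary. For the same reason, any face with $\tau<k$ is joined to a face meeting $K$ by a chain of faces with $\tau<k$, in which consecutive faces share an edge. A region is {\em short} if its boundary has at most $2N$ edges.

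\begin{lemma}\label{pigeon}
Among any $2N+1$ boundary edges of a region of level $k$, there are two of the form $e$ and $f^p(e)$ with $1\le p<k/2$.
\end{lemma}

\begin{proof}
The face outside each of these edges has $\tau<k$. Three of the edges are corresponding sides of such faces in one directed stack, and two of these faces have values of $\tau$ differing by less than $k/2$.
\end{proof}

We need two classical facts. The first is the theorem of Fine and Wilf \cite{FW}: a word with periods $g$ and $s$ and length at least $g+s-\gcd(g,s)$ has period $\gcd(g,s)$. The second is Brouwer's lemma \cite[Proposition~1.3]{Fr}: if an orientation-preserving homeomorphism of the plane has no fixed point and moves an open disk off itself, then so do all its positive powers.

\begin{lemma}\label{key}
Let $p\ge 1$, and let $\gamma\subset U_{2p}$ be an edge path from a vertex $z$ to $f^p(z)$. Then $\gamma$ lies in a short region $X$ of level at most $2p$, and some vertex of $\gamma$ is within distance $40N$ of $\partial X$.
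\end{lemma}

\begin{proof}
{\em Step 1: choice of $X$.} Let $g$ be the least divisor of $p$ for which some region $X$ of level $2g$ contains $\gamma$ and all the points $z,f^g(z),f^{2g}(z),\dots,f^p(z)$. The value $g=p$ qualifies. Note that $f^g(X)$ meets $X$.

Suppose that $f^s(X)$ meets $X$ for some $1\le s<g$, and put $g'=\gcd(g,s)$. For $0\le b\le 2g-2g'$, let $X_b$ be the region of level $2g'$ containing $f^b(X)$. The word $X_0X_1\cdots$ has periods $g$ and $s$, and its length exceeds $g+s-g'$ because $g-s\ge g'$. So it has period $g'$. Then $X_0$ contains $f^{ig'}(X)$ for $0\le ig'\le g$, which contradicts the choice of $g$. Hence there is no such $s$, and $X$ is short by Lemma~\ref{pigeon}. Put $h=f^g$, and let $\ell\le2N$ be the number of vertices of $\partial X$.

{\em Step 2: no returns.} We claim:
\begin{itemize}
\item[$(*)$] If $C\subset X$ is a connected subgraph with $h(C)\cap C=\emptyset$, then no orbit segment $x,h(x),\dots,h^i(x)$ in $X$, with $i\ge1$, has both ends in $C$.
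\end{itemize}
The region $X'$ of level $g$ containing $X$ also contains $h(X)$. Extend $h|X'$ to an orientation-preserving homeomorphism of a $2$-sphere containing the relevant copy of $S$. Let $\Omega$ be the component of the complement of its nonempty fixed set that contains $X'$. Then $h(\Omega)=\Omega$, and the universal cover of $\Omega$ is a plane. Lift the contractible set $X'$, and choose the lift of $h$ that carries the lift of $X$ into it. This lift has no fixed point, and it covers the orbit segments in $X$. Brouwer's lemma, applied to a thin neighborhood of an arc of $C$ joining $x$ to $h^i(x)$, proves $(*)$.

{\em Step 3: the graph $J$.} For $x\in X$ let $\eta(x)$ be the least $i\ge0$ with $h^i(x)\notin\Int X$. It is finite because stacks are finite. Let $J$ be the set of $x$ with $h^{\eta(x)}(x)\in\partial X$. This is a subgraph of the $1$-skeleton, and $\eta$ is locally constant on $X\setminus J$. If $x\in\Int X$ and $h(x)\in X$, then $\eta(h(x))=\eta(x)-1$, and $x\in J$ exactly when $h(x)\in J$. It follows that $\gamma$ meets $J$ in some vertex $v_0$, since otherwise $\eta$ would take different values at its ends.

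The graph $J$ is connected. Indeed, it is the union of the graphs
\[
J_0=\partial X,\qquad J_{i+1}=\partial X\cup h^{-1}\bigl(J_i\cap h(X)\bigr).
\]
Suppose $J_i$ is connected. It is not contained in $\Int h(X)$, for then $X$ would be too, although $X$ and $h(X)$ have equally many faces. So each component of $J_i\cap h(X)$ meets $\partial h(X)$, and $J_{i+1}$ is connected.

{\em Step 4: the distance from $v_0$ to $\partial X$ is at most $20\ell$.} Suppose not. Let $Y$ be a maximal set of vertices of $J$ that contains $v_0$, spans a connected subgraph of $J$, and is disjoint from $h(Y)$. By $(*)$, distinct vertices of $Y$ first reach $\partial X$ at distinct vertices. So $|Y|\le\ell$. Everything below takes place within distance $10\ell$ of $v_0$, hence in $\Int X$.

By maximality, a neighbor $v\notin Y$ of $Y$ in $J$ satisfies $v\in h(Y)$ or $h(v)\in Y$. Then $h(Y)$ or $h^{-1}(Y)$, respectively, is a copy of $Y$ adjacent to $Y$. The map $h$ matches up the neighborhoods of consecutive copies and preserves $J$ there. So the same statement holds for every copy $h^i(Y)$ reached from $Y$ by a path in $J$ of length at most $4\ell$. These copies are disjoint by $(*)$.

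Let $\sA$ be the set of directed edges of $J$ that start in $Y$. Vertices have valence at most four, so $|\sA|\le4\ell$. An edge $a\in\sA$ ends in $h^i(Y)$ for some $|i|\le1$. Let $\iota(a)\in\sA$ be the image under $h^{-i}$ of the reverse of $a$. Let $\sigma(a)\in\sA$ be the image under $h^{-i}$ of the edge that follows $a$ around the component of $X\setminus J$ on its left. Then $\iota$ is an involution, and $\sigma$ is a permutation, being $\iota$ followed by a rotation at each vertex.

Each cycle of $\sigma$ lifts to a walk of length at most $4\ell$ along the boundary of one component of $X\setminus J$. The walk leads from an edge $a$ to an edge $h^i(a)$, passing through all the intermediate copies of $Y$. Since $\eta$ is constant on the component, $i=0$. So the walk is closed, and since $J$ is connected it is the whole boundary of the component.

Choose one such component for each cycle of $\sigma$, and let $y$ count their faces by stack. An edge inside one of these components contributes to both sides of its class. The boundary sides of the components correspond to the elements of $\sA$ under powers of $h$, and $\iota$ pairs each with an equivalent edge seen from the other prism. So $y$ is nonzero and balanced, contrary to Theorem~\ref{disk}(ii).
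\end{proof}

From now on identify $S$ with $S^+$. For $j\ge0$, let $H_j$ be the set of faces that lie in no short region of level $2^j$ or more. Let $\Gamma_j$ be the union of their boundaries, and put $\Gamma_{-1}=\partial S$. Regions are nested or disjoint, so these graphs are connected and increasing. Each cell of $\Gamma_j$ has perimeter $O(N)$. By Theorem~\ref{disk}(iii), $\Gamma_L$ is the whole $1$-skeleton for some $L=O(n)$.

\begin{lemma}\label{near}
Every vertex of $\Gamma_{j+1}$ is within distance $O(N)$ of $\Gamma_j$.
\end{lemma}

\begin{proof}
Regions of level one are short by Lemma~\ref{pigeon}. So $H_0$ consists of the at most $N$ faces with $\tau=0$, which settles the case $j=-1$. Let $j\ge0$, $k=2^j$ and $F\in H_{j+1}$. Faces with $\tau<k$ belong to $H_j$, so it suffices to find one within distance $O(N)$ of $F$.

Suppose first that $\tau(F)<2k$. Follow a chain of distinct faces with $\tau<2k$ from $F$ toward $K$. If none of the first $2N+1$ has $\tau<k$, then they lie in $U_k$, and two of them are $F'$ and $f^p(F')$ with $1\le p<k/2$. Apply Lemma~\ref{key} to a path of length $O(N)$ in these faces. It gives a region of level less than $k$ whose boundary is within distance $O(N)$. The faces just outside this region have $\tau<k$.

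Now suppose that $t=\tau(F)\ge2k$. The region $E$ of level $t$ containing $F$ is not short. At most $N$ faces have $\tau=t$, so a chain of faces with $\tau\le t$ leads from $F$ to $\partial E$ within distance $O(N)$. Take a connected subgraph of $\partial E$ there with $2N+1$ edges. Lemmas~\ref{pigeon} and~\ref{key} give a short region $X\supset E$ whose boundary is within distance $O(N)$. Since $F\in H_{j+1}$, the level of $X$ is less than $2k$. The first case applies to a face just outside $X$.
\end{proof}

The next lemma is the fundamental cycle argument of Lipton and Tarjan \cite{LT}.

\begin{lemma}\label{separator}
Let $Y$ be a cell of $\Gamma_j$, where $j<L$, and give its faces nonnegative weights. There is a connected subgraph $\Theta\supset\partial Y$ of $\overline Y$ with $O(N)$ edges, such that each component of $Y\setminus\Theta$ either lies in a cell of $\Gamma_{j+1}$ or has at most half of the weight.
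\end{lemma}

\begin{proof}
Join the vertices of $\Gamma_{j+1}$ in $Y$ to $\partial Y$ by a forest $T$ of shortest paths. These have length $O(N)$ by Lemma~\ref{near}. Cut the cells of $\Gamma_{j+1}\cup T$ in $Y$ by auxiliary diagonals into polygons with at most three sides, and put the weight of each face at a generic point of it. The edges not in $T\cup\partial Y$ are dual to a tree of valence at most three. So there is a polygon whose removal leaves subtrees with at most half of the weight each. It lies in a cell $Y'$ of $\Gamma_{j+1}$. Let $\Theta$ consist of $\partial Y$, $\partial Y'$, and the paths of $T$ from the corners of the polygon and from one vertex of $\partial Y'$. A component of $Y\setminus\Theta$ outside $Y'$ lies within one subtree.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cuts}]
We obtain $\Lambda_{i+1}$ by cutting each cell $P$ of $\Lambda_i$ that is not a face in two ways.

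First let $j(P)$ be the largest $j$ for which $P$ lies in a cell of $\Gamma_j$. Apply Lemma~\ref{separator} to this cell, giving weight one to the faces of $P$ and zero to the others. Each resulting piece of $P$ has at most half as many faces as $P$, or has a larger value of $j(P)$.

Second, weight each face of $P$ by the number of its sides on $\partial P$. Choose the largest $j$ for which a cell of $\Gamma_j$ has more than half of this weight. If $j=L$, the perimeter of $P$ is bounded and no cut is needed. Otherwise apply Lemma~\ref{separator} to this cell. Each resulting piece of $P$ inherits at most half of the perimeter of $P$.

Add to $\Lambda_i$ the parts of both graphs that lie in $P$. Each graph is connected and is not contained in $P$, so $\Lambda_{i+1}$ is connected. We have added $O(N)$ edges in $P$, and the new cells have perimeter at most half that of $P$ plus $O(N)$. So all perimeters remain $O(N)$. By Theorem~\ref{disk}(iii), all cells are faces after $L+O(n)=O(n)$ generations.
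\end{proof}

\section{Proof of Theorem~\ref{grid}}

We first turn $S$ into a rectangular disk, and then combine the results of \S2--\S5.

\begin{lemma}\label{rect}
The disk $S$ has the structure of a rectangular disk $Q$ with boundary $G(\sD)$, up to the order of the rows from each page. The columns of $Q$ are the vertices of $S$, and every edge of $S$ crosses the pattern twice.
\end{lemma}

\begin{proof}
We describe a non-crossing system of chords of $\beta$ that changes as a time parameter runs once around the pages.

In each wedge, the boundaries of the faces are the union of two non-crossing matchings $M_0$ and $M_1$ of the same vertices, one in each bounding page. If $M_0\neq M_1$, some complementary region of $M_0$ is adjacent to two chords of the same curve. Otherwise the natural map from the tree dual to $M_0$ to the tree dual to the curves would be locally injective. It would then be injective, and each curve would contain just one chord of $M_0$. Let $p_1p_2$ and $p_3p_4$ be two such chords, with their ends in cyclic order. Replace them by $p_2p_3$ and $p_4p_1$. This {\em saddle} splits the curve in two. Repeating, we pass from $M_0$ to $M_1$ using $k-1$ saddles for each face with $2k$ vertices, so the chords sweep out a disk for each face. At each page, we delete the arcs of $K$ whose faces lie in the preceding wedge and insert those whose faces lie in the next. Altogether the chords sweep out a copy of $S$.

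Keep a marker in one complementary region of the current chords. Associate to each chord the arc of $\beta$ that it separates from the marker. Before each saddle, deletion or insertion, move the marker to the region where this takes place, crossing one chord at a time. At the end, return it to its initial region. Every crossing of a chord by the marker also counts as an event. Give each event its own time, which is a row of $Q$.

A chord that has arc $I$ between two successive events involving it, at times $y$ and $y'$, gives a tile $I\times[y,y']$. At a saddle, $[p_1,p_2]$ and $[p_3,p_4]$ are succeeded by $[p_2,p_3]$ and $[p_4,p_1]$. When the marker crosses a chord, $[p,p']$ is succeeded by $[p',p]$. This gives (R2). The vertices involved in an event lie on the boundary of the marker's region, so they lie in the arc of no other chord. This gives (R1).

An edge of $S$ not on $K$ runs across a tile from its left vertex to its right vertex, and can be drawn to cross each color once. An edge on $K$ consists of two boundary edges of $Q$.
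\end{proof}

\begin{proof}[Proof of Theorem~\ref{grid}]
One row shuffle takes $G(\sD)$ to $\partial Q$. Enlarge $Q$ by Lemma~\ref{collar}, using $O(n)$ rectangle moves. Every region of the pattern that meets $S$ now corresponds to an interior vertex, and this remains so when bigons in $S$ are removed. So Lemma~\ref{bigon} applies to all such bigons.

The pattern has no closed curve in $S$. Indeed, every curve of a rectangular disk has crossings, so an innermost closed curve encloses a bigon. Removing the bigon keeps a closed curve and reduces the number of tiles, and this cannot go on forever. Thus the pattern in $S$ consists of $O(n)$ arcs, and \S3 applies.

All columns in $S$ are vertices of $S$, so every bigon inside a face corresponds to a row. This remains true as such bigons are removed. Hence one row shuffle makes the pattern taut in every face of $S$, that is, in every cell of the graph $\Lambda_q$ of Theorem~\ref{cuts}.

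Suppose that the pattern is taut in every cell of $\Lambda_{i+1}$. By Theorems~\ref{cuts} and~\ref{merge}, it can be made taut in any one cell of $\Lambda_i$ in $O(n\log n)$ steps, without changing it near $\Lambda_i$. We do this in all cells simultaneously. In each step we remove first the column bigons and then the row bigons, which changes the boundary by two shuffles. After $q\cdot O(n\log n)=O(n^2\log n)$ shuffles, the pattern is taut in $S$.

The enlarged disk now has $O(n^2)$ tiles, and Lemma~\ref{finish} completes the proof.
\end{proof}

\section{Reidemeister moves and shuffles}

In this section we bound the cost of the moves in Theorem~\ref{grid}. During a shuffle a column may circle $\TT$ many times, so it is too expensive to perform the exchanges one by one.

\begin{theorem}\label{cost}
If two grid diagrams of size at most $m$ differ by a shuffle or a rectangle move, then their planar diagrams are related by $O(m^3)$ Reidemeister moves, through diagrams with $O(m^2)$ crossings.
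\end{theorem}

We use two standard estimates. A {\em pass move} replaces an overpass by another overpass with the same ends and disjoint interior, or does the same for underpasses. If both diagrams have at most $c$ crossings, a pass move takes $O(c+1)$ Reidemeister moves, through diagrams with $O(c+1)$ crossings. One sweeps the arc across the disk between its two positions, meeting each crossing and edge there a bounded number of times.

Second, two regular projections of a polygon with $O(m)$ edges are related by $O(m^3)$ Reidemeister moves. Move the direction of projection along a generic line. Each move involves at most three edges, and for given edges it occurs at a root of a polynomial of bounded degree.

Let $G$ be a grid diagram, cut open to a square. Its {\em chord diagram} $C(G)$ has a point on a convex curve for each row and a straight chord for each column. Where two chords cross, the column with the larger coordinate is on top. We place the points so that no three chords are concurrent.

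\begin{lemma}\label{chord}
The planar diagram of $G$ and $C(G)$ are related by $O(m^3)$ Reidemeister moves, through diagrams with $O(m^2)$ crossings. The same holds with the roles of rows and columns exchanged.
\end{lemma}

\begin{proof}
Lift each point $(x,y)$ of $G$ to $(x,y,y^2)$, and join the points in each row and column by straight segments. The columns pass above the rows, so the projection of this polygon along the third axis is the planar diagram of $G$. Its projection in a direction close to the first axis is $C(G)$, with at most one kink for each row. For the other version use $(x,y,-x^2)$.
\end{proof}

For conflicting columns $u$ and $v$, put $w(u,v)=1$ if $v$ has the larger coordinate and $w(u,v)=0$ otherwise. Fix a column $o$. The {\em depth} $d(v)$ is the least sum of $w$ along a chain of conflicting columns from $o$ to $v$. Such chains exist because $G$ is a knot. The depths of conflicting columns differ by at most one, and if they differ then the deeper column is on top. Let $C^*(G)$ be obtained from $C(G)$ by switching all crossings between chords of different depths.

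\begin{lemma}\label{invariant}
The diagram $C^*(G)$ is unchanged by column shuffles.
\end{lemma}

\begin{proof}
In $C^*(G)$ the chord $v$ is above $u$ exactly when $w(u,v)+d(u)-d(v)=1$. Suppose that a shuffle carries each column $v$ across the cut $a(v)$ times, counted with sign. Then $w(u,v)$ changes by $a(u)-a(v)$, and $d(v)$ changes by $a(o)-a(v)$. So $w(u,v)+d(u)-d(v)$ is unchanged.
\end{proof}

\begin{lemma}\label{switch}
At most $4m$ pass moves take $C(G)$ to $C^*(G)$, through diagrams with $O(m^2)$ crossings.
\end{lemma}

\begin{proof}
For $j=0,1,\dots$ in turn, we switch the crossings between depths $j$ and $j+1$. Let $W$ be the set of chords of depth at most $j$; their union is connected. The ends of these chords divide the convex curve into open arcs. For each arc, cut off a {\em cap} containing all chords with both ends in that arc. Call the chords that are neither in $W$ nor within a cap {\em connecting}. Since $W$ is connected, every connecting chord conflicts with a chord of $W$, and so has depth $j+1$. We must move the connecting chords from above $W$ to below it. We use at most four pass moves for each, which proves the lemma.

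By a planar isotopy, pull each cap outward, so that it is attached by a cable of parallel strands of connecting chords. Both sides of each cable border the unbounded region. In a cable with $k$ strands, number the strands from left to right, and mark slots $1,\dots,k$ along it, starting from the cap. We shall give strand $i$ a loop in slot $i$. Coming from the cap, this loop runs to the right over strands $i+1,\dots,k$, and returns under them. Strand $i$ takes no part in the loops of later slots.

Treat the connecting chords from the highest to the lowest. The part of the current chord between its two slots is an overpass. Reroute it to go right over the strands of the first cable, then through the unbounded region, and then in over the strands of the second cable from the right. The part in the unbounded region has no crossings, so it is an underpass. Reroute this part to go back under the first cable, along the old route beneath everything, and out under the second cable. If an end of the chord is an end of a chord of $W$, it borders the unbounded region already and needs no loop. When all connecting chords have been treated, they lie below $W$, in their original order, and every strand of every cable has its loop.

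It remains to remove the loops from a cable. For $i=1,\dots,k$ in turn, consider strand $i$ from the cap to the rightmost point of its loop. This is an overpass, since the outgoing halves of the earlier loops have already been moved. Reroute it with no crossings, by turning left and going around the cap outside the routes of strands $1,\dots,i-1$. At the end the cable has no crossings and spirals once around the cap. Rotating the cap in the plane undoes the spiral.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cost}]
For a column shuffle from $G$ to $G'$, pass from $G$ through $C(G)$, $C^*(G)=C^*(G')$ and $C(G')$ to $G'$. By the three lemmas this takes $O(m^3)$ moves. Row shuffles are symmetric. Changing where the torus is cut is a special case of these.

A rectangle move that uses two corners is a shuffle. If it uses three corners, two of them form a column, which can be shuffled across the rectangle until it is next to the opposite side. We may assume that the torus is not cut through the rectangle. The two adjacent columns and the short row between them then form an overpass, which is straightened to a single column by a bounded number of pass moves. A move that uses one corner is the inverse of one that uses three.
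\end{proof}

\section{Proof of Theorem~\ref{main}}

\begin{proof}[Proof of Theorem~\ref{main}]
Adding the kinks in \S4 takes at most $n$ moves. The resulting diagram is the projection to the equatorial sphere of the knot $K$ constructed there. By a planar isotopy, make $\beta$ convex and make the arcs of $K$ in the inner page straight. Move the arcs in the upper page onto straight chords as overpasses. Then move the arcs in the lower page, and finally those in the outer page, onto straight chords as underpasses. After these $O(n)$ pass moves the chords are stacked in the cyclic order of the pages. So we have the chord diagram of the rows of $G(\sD)$, up to a mirror image that does not affect the count. By Lemma~\ref{chord}, we reach the planar diagram of $G(\sD)$ after $O(n^3)$ Reidemeister moves in all.

Theorem~\ref{grid} takes $G(\sD)$ to a grid diagram of size two, whose planar diagram is trivial, by $O(n^2\log n)$ shuffles and rectangle moves. By Theorem~\ref{cost}, each costs $O(n^3)$ Reidemeister moves. The total is $O(n^5\log n)$, and every diagram used has $O(n^2)$ crossings.
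\end{proof}

\paragraph{Remark.}
The bound is a product of three factors: $O(n)$ generations of cuts, $O(n\log n)$ steps for each generation, and $O(n^3)$ Reidemeister moves for each step. We do not know how to lower any of them by a power of $n$, nor do we know a lower bound better than that of \cite{HN}. Whether $O(n^2)$ moves always suffice remains open.

\end{document}
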